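# Freeness of 2×2 integer matrix semigroups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a finite set of $2\times2$ integer matrices generates a free semigroup. This holds for a fixed number of nonsingular matrices with positive entries, and it settles the last open dimension of the freeness problem. The proof adapts an idea of Bringmann, Ikenmeyer and Zuiddam: products of $2\times 2$ matrices can square a quantity if an error of higher order in a small parameter is allowed. Our parameter is small $3$-adically.

## 1. Introduction

Matrices $A_1,\dots,A_g$ are *free* if distinct words $i_1\cdots i_r$ give distinct products $A_{i_1}\cdots A_{i_r}$. The *freeness problem* asks whether given matrices are free.

### Previous results

- Klarner, Birget and Satterfield [13] proved in 1991 that freeness is undecidable for $3\times3$ nonnegative integer matrices. Cassaigne, Harju and Karhumäki [7] extended this to triangular $3\times3$ matrices. They also showed that pairs of words do not embed in $\mathbb C^{2\times2}$, so the standard reduction from Post's correspondence problem fails in dimension two.
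- The $2\times2$ case is posed as an open problem in [7, 5, 8]. It is decidable inside $\mathrm{GL}_2(\mathbb Z)$ [8], and non-freeness in $\mathrm{SL}_2(\mathbb Z)$ is NP-complete [14, 3].
- Markov's problem of whether two finitely generated matrix semigroups intersect is undecidable in dimension three [11]. The survey [10] lists it as open in $\mathrm{GL}_2(\mathbb Q)$.
- *Mortality*, which asks whether some product is zero, was recently proved undecidable for $2\times2$ integer matrices [16]. That problem has a fixed target and needs a singular matrix. For nonsingular $2\times2$ integer matrices, membership of a fixed target is decidable [17]. We use nothing from [16].

To my knowledge, neither decidability nor undecidability of $2\times 2$ freeness was known.

### New results

**Theorem 1.** Let $W\subseteq\mathbb N$ be recursively enumerable. There are an integer $g$, a partition $\{1,\dots,g\}=\mathcal X\sqcup\mathcal Y$, and an algorithm with the following property. Given $t\in\mathbb N$, it computes distinct nonsingular $2\times2$ matrices $A_1,\dots,A_g$ with positive integer entries such that:

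- **(a)** if $t\in W$, then some nonempty product of matrices indexed by $\mathcal X$ equals a product of matrices indexed by $\mathcal Y$;
- **(b)** if $t\notin W$, then the vectors $A_{i_1}\cdots A_{i_r}\binom11$ belonging to distinct words are pairwise non-proportional.

Taking $W$ to be the halting set gives the following.

**Corollary 2.** For a fixed number of nonsingular $2\times2$ matrices with positive integer entries, each of these problems is undecidable, and indeed $\Pi^0_1$-complete:

1. freeness;
2. disjointness of two finitely generated semigroups;
3. injectivity of the map $i_1\cdots i_r\mapsto A_{i_1}\cdots A_{i_r}\binom11$.

### The idea

Products of $2\times2$ matrices with affine linear entries cannot compute every polynomial [1]. Bringmann, Ikenmeyer and Zuiddam [6, Lemmas 3.3 and 3.4] showed that they can do so approximately. Their construction cancels the leading terms in a small parameter so that a square survives, and then obtains products from squares by polarization.

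We use the same mechanism, rebuilt for triangular matrices as identity (2) below. The small parameter is produced by a high power of a generator and is divisible by a high power of $3$. The error terms then disappear in a congruence, and a size bound turns that congruence into an exact Diophantine equation.

Section 2 carries this out. Section 3 expresses the congruences as the equality of two products of triangular matrices, controlled by a finite automaton. Section 4 removes the automaton.

Several other ingredients have precedents. Hilbert's tenth problem was applied to matrix products in higher dimension in [2, 9]. Products of factors $1+\eta x$ appear in border complexity in [12]. Encoding states by conjugation appears in [4]. Section 4 is a ping-pong argument in the style of Tits [18], run at several primes at once.

Throughout, $\mathbb N$ contains $0$, and $v_p$ is the $p$-adic valuation. We use two classical theorems.

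- **Davis–Putnam–Robinson–Matiyasevich** [15]. There are polynomials $P,P'$ with coefficients in $\mathbb N$ such that $t\in W$ if and only if $P(t,\mathbf x)=P'(t,\mathbf x)$ has a solution over $\mathbb N$.
- **Gordan's lemma.** The solutions in $\mathbb N^J$ of a homogeneous linear system with integer coefficients form a finitely generated monoid.

## 2. From equations to congruences

Introduce a variable for each intermediate value in $P=P'$. Replace each product $z=xy$ by $(x+y)^2=x^2+y^2+z+z$. This gives a fixed system $\Sigma$ whose equations have the forms
$$x+y=z\qquad\text{and}\qquad x^2=z .$$
Three of its variables are constants, with values $0$, $1$ and $t$. The others are unknowns. The system is solvable over $\mathbb N$ if and only if $t\in W$.

For each equation $x^2=z$, we also include unknowns for $2x$ and $z+1$, together with the addition equations that define them.

The following identities hold in $\mathbb Z[\eta,x,y,z]$:
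$$(1+\eta x)(1+\eta y)-(1+\eta z)=\eta\,(x+y-z)+O(\eta^2),\tag{1}$$
$$(1+\eta x)^2\bigl(1+\eta(z+1)\bigr)-(1+2\eta x)(1+\eta z)(1+\eta)=\eta^2(x^2-z)+O(\eta^3).\tag{2}$$
Accordingly, give each equation $e$ a *level* and two triples of variables $I_e,I'_e$:

- $x+y=z$ has level $2$, with $I_e=(x,y,0)$ and $I'_e=(z,0,0)$;
- $x^2=z$ has level $3$, with $I_e=(x,x,z+1)$ and $I'_e=(2x,z,1)$.

Create one *test* $[x]$ for each variable $x$, and two tests $[e],[e']$ for each equation $e$. A test $j$ has the following data.

| test $j$ | level $d_j$ | offset $t_j$ | flag $f_j$ |
|---|---|---|---|
| $[x]$, for a constant $x$ | $3$ | the value of $x$ | $0$ |
| $[x]$, for an unknown $x$ | $3$ | $0$ | $1$ |
| $[e]$ or $[e']$ | the level of $e$ | $0$ | $0$ |

Number the tests $1,\dots,J$ in order of nondecreasing level, and put $d_0=0$. Then $J\ge3$ and $d_J=3$.

Let $U$ be the monoid of all $u\in\mathbb N^J$ that satisfy, for every equation $e$,
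$$u_{[e]}+\sum_{x\in I_e}u_{[x]}=u_{[e']}+\sum_{x\in I'_e}u_{[x]}.\tag{3}$$

Let $R$ be a positive integer with $R\equiv4\pmod 9$, and let $B_1,\dots,B_J$ be integers in $[2,R^2]$. These will be fixed in Section 3. Choose an integer $C$ with $3^C>2(t+R^2)^2$, and define
$$E_j(u,m,T)=R^{u+1}\Bigl(1+R(15R)^m\bigl(1+R(t_j+T)\bigr)\Bigr)-1 .$$

A *certificate* consists of an integer $h\ge1$, a vector $u\in U$, and integers $0\le T_j<B_j^{f_jh}$ such that, with $m=Ch$, every test $j$ passes:
$$3^{d_jm}\ \big|\ E_j(u_j,m,T_j).\tag{4}$$

**Lemma 3.** A certificate exists if and only if $t\in W$.

*Proof.* We work in the ring of rationals with denominator prime to $3$. For $m\ge1$ put
$$\varepsilon=R(15R)^m,\qquad \eta=\frac{\varepsilon R}{1+\varepsilon}.$$
Then $v_3(\varepsilon)=v_3(\eta)=m$. Give the variable $x$ the value $t_{[x]}+T_{[x]}$. The test $[x]$ then says
$$R^{-u_{[x]}-1}\equiv(1+\varepsilon)(1+\eta x)\pmod{3^{3m}}.$$
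If all variable tests pass and (3) holds, it follows that
$$R^{u_{[e]}-u_{[e']}}\equiv\frac{\prod_{x\in I_e}(1+\eta x)}{\prod_{x\in I'_e}(1+\eta x)}\pmod{3^{3m}}.\tag{5}$$
Suppose $e$ has level $d$ and the test $[e]$ passes. Then $[e']$ passes exactly when the left side of (5) is $1$ modulo $3^{dm}$.

*Suppose a certificate exists.* Every variable has value at most $H=(t+R^2)^h$, and $2H^2<3^m$. For an addition equation, (5) and (1) give $3^m\mid x+y-z$. Hence $x+y=z$. In particular, the auxiliary unknowns for $2x$ and $z+1$ have the right values. For a squaring equation, (5) and (2) now give $3^m\mid x^2-z$. Hence $x^2=z$, and $\Sigma$ is solvable.

*Suppose $\Sigma$ is solvable.* Choose $h\ge1$ so that every unknown in a solution is less than $2^h$. Let $T_{[x]}$ be the value of the unknown $x$, and let the other $T_j$ be $0$.

Since $R\equiv4\pmod9$, the powers of $R$ run periodically through all residues modulo $3^{3m}$ that are $1$ modulo $3$. So each test is passed by arbitrarily large values of $u_j$. Choose the $u_{[x]}$ to pass their tests. For each $e$, choose a passing $u_{[e]}$ so large that the number $u_{[e']}$ defined by (3) is nonnegative. By (5), (1) and (2), the test $[e']$ passes too. ∎

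## 3. From congruences to an affine automaton

An *affine automaton* is a finite directed multigraph in which each edge has an integer *multiplier* $a\ge2$ and an integer *digit* $b$. The *label* of the edge is $\begin{pmatrix}a&b\\0&1\end{pmatrix}$. The label of a path is the product of its edge labels, from left to right.

Thus a path with edges $(a_1,b_1),\dots,(a_r,b_r)$ has
$$\text{multiplier }\ a_1\cdots a_r\qquad\text{and}\qquad\text{value }\ \sum_i a_1\cdots a_{i-1}b_i .$$
These are the two upper entries of its label. A *collision* is a pair of distinct paths with the same endpoints and the same label.

We build an automaton that has a collision exactly when a certificate exists.

### 3.1 Construction

Let $u^{(2)},\dots,u^{(k)}$ generate $U$. Define the following linear forms in $n=(n_1,\dots,n_k)$, all with coefficients in $\mathbb N$:
$$h=n_1,\qquad m=Cn_1,\qquad u=\sum_{i\ge2}n_iu^{(i)},$$
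$$\sigma=Jm+\sum_ju_j,\qquad w=30\Bigl(\sigma+\sum_in_i\Bigr).$$

The automaton has a source, a sink, and two otherwise disjoint chains of states from source to sink. We call these chains the *tracks* $\mathcal X$ and $\mathcal Y$. Each track has the following states, in this order:

- opening states $1,\dots,k$;
- for $j=1,\dots,J$, the five states $(j,1),\dots,(j,5)$;
- a balancing state;
- closing states $1,\dots,k$.

Each listed state is entered from the preceding state by an *entry edge* of multiplier $R$, and it carries one or more loops. The last state of each track has an edge to the sink with multiplier $R$ and digit $0$.

In the tables, "length" is the number of loop edges that a path is *intended* to use at that state. The graph itself imposes no such restriction.

**Track $\mathcal X$**

| state | entry digit | factor | type | length |
|---|---|---|---|---|
| opening $i$ | $0$ | – | master $i$ | $n_i$ |
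| $(j,1)$ | $0$ | $35$ | tagged | $(d_j-d_{j-1})m$ |
| $(j,2)$ | $-1$ | $1$ | untagged | $u_j$ |
| $(j,3)$ | $1$ | $15$ | untagged | $m$ |
| $(j,4)$ | $1+Rt_j$ | $1$ | tagged, full | $f_jh$ |
| $(j,5)$ | $0$ | $1$ | tagged | $2w$ |
| balancing | $0$ | $15$ | tagged | $3m$ |
| closing $i$ | $0$ | $1$ | tagged | $n_i$ |

**Track $\mathcal Y$**

| state | entry digit | factor | type | length |
|---|---|---|---|---|
| opening $i$ | $0$ | $1$ | tagged | $n_i$ |
| $(j,1)$ | $0$ | $15$ | tagged | $(d_j-d_{j-1})m$ |
| $(j,2)$ | $\delta$ | $1$ | tagged, full | $w$ |
| $(j,3)$ | $0$ | $15$ | tagged | $m$ |
| $(j,4)$ | $0$ | $1$ | tagged | $u_j+f_jh$ |
| $(j,5)$ | $0$ | $1$ | tagged | $w$ |
| balancing | $0$ | $35$ | tagged | $3m$ |
| closing $i$ | $0$ | – | master $i$ | $n_i$ |

The entry $\delta$ means that there is one entry edge for each $\delta\in[0,R)$ coprime to $10$.

Choose distinct primes greater than $7$: a *tag* $p_s$ for each tagged state $s$, and $k$ further tags $p_1,\dots,p_k$. Write the length of a tagged state $s$ as $\sum_i\ell_{s,i}n_i$. The loops have the following multipliers:

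- at an untagged state, $R\cdot\text{factor}$;
- at a tagged state $s$, $R\cdot\text{factor}\cdot p_s$;
- at master $i$ of either track, $R\,p_i\prod_sp_s^{\ell_{s,i}}$, where $s$ runs over the tagged states of the *other* track.

A full state with loop multiplier $a$ has one loop for each digit $0,\dots,a-1$. Every other listed state has a single loop, with digit $0$.

We make one addition, to force $n_1\ge1$. On track $\mathcal X$, insert a loopless state directly after the source. The edge from the source to it has the same label as the loop at master $1$ of $\mathcal X$. We count this edge as one use of that loop.

Let $\Pi$ be the product of all tags. Neither $\Pi$ nor the number of states depends on $R$ or $t$. Choose $K$, at least the number of states, such that
$$R=2^K\cdot35\cdot\Pi\quad\text{satisfies}\quad R\equiv4\pmod9\quad\text{and}\quad R\ge\Pi^4.$$
This is possible because $2$ is a primitive root modulo $9$. Let $B_j\le R^2$ be the loop multiplier at state $(j,4)$ of $\mathcal X$.

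The underlying graph does not depend on $t$, and the labels are computable from $t$.

A path with $L$ edges has a multiplier of the form
$$a=R^L\,15^\alpha\,35^\beta\prod_{\text{tags }p}p^{\gamma_p}.\tag{6}$$
Here
$$v_2(a)=KL,\qquad v_7(a)=L+\beta,\qquad v_5(a)=L+\alpha+\beta,\qquad v_p(a)=L+\gamma_p.$$
So the valuations of $a$ at the primes dividing $R$ determine every exponent in (6), and hence $a$ itself. In particular, colliding paths have equally many edges.

### 3.2 Collisions

**Lemma 4.** No two paths in the same track collide.

*Proof.* Suppose two do, and cancel their longest common prefix. They have equally many edges, so both remainders are nonempty. The remainders collide and begin with different edges at the same state. There are three cases.

- *Both first edges are loops, or both are entry edges.* They have the same multiplier and different digits modulo that multiplier. So the two values differ.
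- *One is a loop at a tagged or master state, and the other leaves that state.* No later edge of the track contributes to the exponent $\gamma_p$ of that state's own tag. So this exponent is positive for one path and zero for the other.
- *One is a loop at an untagged state, and the other leaves that state.* All multipliers are even. The first path starts with digit $0$, so its value is even. The second starts with digit $1$ or $1+Rt_j$, so its value is odd.

Each case is a contradiction. ∎

**Lemma 5.** The automaton has a collision if and only if a certificate exists. Every collision consists of two source-to-sink paths, one on each track.

*Proof.* The second statement follows from Lemma 4.

Consider one source-to-sink path on each track. Let $X_j$ and $Y_j$ be the multipliers of their prefixes that end just before the entry edge of $(j,2)$.

Suppose the $\mathcal X$-path uses the loops at $(j,2)$ and $(j,3)$ exactly $u'_j$ and $m'_j$ times. Let $T_j$ be the value of its sequence of loops at $(j,4)$. Reading off the tables, the values of the two paths are
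$$\sum_jX_j\,E_j(u'_j,m'_j,T_j)\qquad\text{and}\qquad\sum_jY_jF_j,\tag{7}$$
where $F_j$ is the value of the entry edge and loops at $(j,2)$ on $\mathcal Y$.

Both $E_j\equiv-1\pmod R$ and $F_j\equiv\delta\pmod R$ are coprime to $10$. Suppose the full states have their intended lengths. Then $T_j$ ranges over exactly the integers in $[0,B_j^{f_jh})$, and $F_j$ can be any integer in $[0,R^w)$ coprime to $10$.

We will use the following bounds, valid when $n_1\ge1$:
$$1\le h\le m,\qquad 3m+u_j\le\sigma\le w/30,\qquad 2(t+2)\le3^m\le R^m .$$
Every intended length is at most $2w$. So if all tagged and master states have their intended lengths, the product over tags in (6) is at most $\Pi^{2w}\le R^{w/2}$.

**A certificate gives a collision.** Choose $n$ that yields the given $h$ and $u$. Use the intended length at every state, and choose digits that give the required $T_j$.

The two paths have equally many edges. Both have $\alpha=(J+3)m$ and $\beta=3m$. Their tag exponents agree by the definition of the master loops. So their multipliers are equal.

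The prefixes defining $X_j$ and $Y_j$ also have equally many edges. The $\mathcal X$-prefix contains all the master loops of $\mathcal X$, while the $\mathcal Y$-prefix contains none of those of $\mathcal Y$. Hence
$$X_j/Y_j=(7/3)^{d_jm}\,\tau_j,$$
where $\tau_j\le R^{w/2}$ is a positive integer composed of tags. By (4), the number
$$F_j:=\frac{X_j}{Y_j}\,E_j(u_j,m,T_j)$$
is a positive integer coprime to $10$.

We have $t_j\le R^m$, $T_j<R^{2m}$ and $R(15R)^m\le R^{2m+1}$. These give $E_j<R^{u_j+4m+5}\le R^{u_j+9m}$. Also $(7/3)^3<R$. Therefore
$$F_j<R^{u_j+10m+w/2}<R^w .$$
So the digits on $\mathcal Y$ can be chosen to produce $F_j$. The two values in (7) then agree.

**A collision gives a certificate.** We proceed in three steps.

*Step 1: the tagged lengths are as intended.* Let $n_i$ be the number of uses of master loop $i$ on $\mathcal X$, so that $n_1\ge1$. Evaluate all the linear forms at this $n$. In particular, $u\in U$.

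Compare the exponents in (6) for the two paths. The tag $p_i$ shows that master loop $i$ on $\mathcal Y$ is also used $n_i$ times. Each tag $p_s$ then shows that the tagged state $s$ has its intended length. Finally, the exponents $\alpha$ and $L$ give
$$\sum_jm'_j=Jm,\qquad\sum_ju'_j=\sum_ju_j.\tag{8}$$
Thus the untagged loops are used $\sigma$ times in total.

*Step 2: the sums in (7) agree term by term.* Write $E'_j=E_j(u'_j,m'_j,T_j)$, and put
$$\Delta_j=\sum_{i\le j}(X_iE'_i-Y_iF_i).$$
We know that $\Delta_J=0$. Fix $j<J$.

Let $L_i$ be the number of edges in the prefix defining $Y_i$. Then $L_{i+1}\ge L_i+2w$. By (8), the prefix defining $X_i$ has at least $L_i-\sigma$ edges. Since $\Delta_j=-\sum_{i>j}(X_iE'_i-Y_iF_i)$, we get
$$R^{L_j+2w-\sigma}\ \big|\ \Delta_j.\tag{9}$$

On the other hand, $\Delta_j$ is the difference of the values of two prefixes. One runs through the loops at $(j,4)$ on $\mathcal X$ and has at most $L_j+\sigma+h+3$ edges. The other runs through the loops at $(j,2)$ on $\mathcal Y$ and has $L_j+w+1$ edges, which is the larger bound. So each prefix has multiplier at most
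$$R^{L_j+w+1}\cdot15^{(J+3)m}\,35^{3m}\,R^{w/2}\le R^{L_j+3w/2+3\sigma+1}.$$

Every edge satisfies $|b|\le(t+2)a$ and $a\ge2$. Hence the value of a path is, in absolute value, at most $2(t+2)\le R^\sigma$ times its multiplier. Since $w/2\ge15\sigma$,
$$|\Delta_j|\le2R^{L_j+3w/2+4\sigma+1}<R^{L_j+2w-\sigma}.$$
Together with (9), this gives $\Delta_j=0$. Therefore
$$X_jE'_j=Y_jF_j\qquad\text{for all }j.\tag{10}$$

*Step 3: the untagged lengths are as intended.* Since $E'_j$ and $F_j$ are coprime to $10$, equation (10) gives $v_2(X_j)=v_2(Y_j)$ and $v_5(X_j)=v_5(Y_j)$. By Step 1, these two equalities imply
$$\sum_{i<j}(u'_i+m'_i)=\sum_{i<j}(u_i+m),\qquad\sum_{i<j}m'_i=(j-1)m .$$
By (8), both also hold for $j=J+1$. Taking differences gives $m'_j=m$ and $u'_j=u_j$ for all $j$.

All lengths are now as intended, so $v_3(Y_j)-v_3(X_j)=d_jm$. Equation (10) then gives (4). Hence $h$, $u$ and $(T_j)$ form a certificate. ∎

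## 4. Removing the automaton

In a semigroup, generators may be multiplied in any order. We must therefore make sure that words which are not paths create no new relations.

Every word $\mathbf e=e_1\cdots e_r$ over the set of edges splits uniquely into maximal paths, which we call its *runs*. Matrices act on the projective line by Möbius transformations.

**Lemma 6.** One can compute an integer $M$ and matrices $G_e\in\mathrm{GL}_2(\mathbb Q)$, one for each edge, with the following properties. Write $G_{\mathbf e}=G_{e_r}\cdots G_{e_1}$.

1. If $\mathbf e$ is a path, then $G_{\mathbf e}$ depends only on its endpoints and its label.
2. Each $G_e$ maps the real interval $[-M,M]$ into $(-M,M)$.
3. For every word $\mathbf e$, the number $G_{\mathbf e}(0)$ determines the number of runs, and the endpoints and label of each run.

*Proof.* Number the states by distinct integers in $[1,K]$. Choose an integer $M\ge2$ that bounds the absolute values of all digits. Choose $N$ with $2^N>2M+K+2$. Put
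$$\lambda=R^{2N+1},\qquad z_q=\frac{2^{K-q}}{R},\qquad c_q=\begin{pmatrix}\lambda+q&-qz_q\\1&\lambda-z_q\end{pmatrix}.$$
Then $0<z_q<1$ and $\det c_q=\lambda(\lambda+q-z_q)\ne0$. Also $v_2(z_q)=-q$, and $v_p(z_q)=-1$ for each odd prime $p\mid R$.

For an edge $e$ from $q$ to $q'$ with label $g_e$, define
$$G_e=c_{q'}\,g_e^{-1}\,c_q^{-1}.$$
Along a path the inner factors cancel. So a path from $q$ to $q'$ with label $g$ gives the matrix $c_{q'}g^{-1}c_q^{-1}$. This proves property 1.

**Real estimates.** Direct calculation gives
$$c_q(y)-y=\frac{(q-y)(y-z_q)}{\lambda+y-z_q},\qquad c_q^{-1}(y)-y=\frac{(y-q)(y-z_q)}{\lambda+q-y}.$$
If $|y|\le M+1$, then $|y-q|$ and $|y-z_q|$ are less than $2^N$. So both displayed quantities have absolute value at most $1$.

The map $g_e^{-1}(y)=(y-b)/a$ sends $[-M-1,M+1]$ into $(-M+1,M-1)$, because $(2M+1)/R<M-1$. Composing the three maps proves property 2.

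**$p$-adic estimates.** Let $p$ be a prime dividing $R$. We have
$$c_q(y)-q=\lambda+\frac{\lambda(z_q-q-\lambda)}{y-z_q+\lambda}.$$
Since $Rz_q$ is an integer, the numerator has valuation at least $2N$. Consequently, for rational $y$,
$$v_p(y-z_q)<N\quad\Longrightarrow\quad v_p\bigl(c_q(y)-q\bigr)\ge N.\tag{11}$$
Note also that $v_p(q-q')<N$ for distinct $q,q'\in\{0,\dots,K\}$.

**The orbit of $0$.** Let $\mathbf e$ have $s$ runs. Say run $i$ goes from $q_i$ to $q'_i$ and has multiplier $a_i$ and value $b_i$. Put $q'_0=0$. By maximality of the runs, $q_i\ne q'_{i-1}$ for every $i\geq 1$.

Set $\omega_0=0$, and for $i\ge1$ set
$$x_i=c_{q_i}^{-1}(\omega_{i-1}),\qquad y_i=\frac{x_i-b_i}{a_i},\qquad\omega_i=c_{q'_i}(y_i).$$
Then $\omega_s=G_{\mathbf e}(0)$. By the real estimates, all these points are finite rationals, and $|x_i|\le M+1$.

We claim that, for every prime $p\mid R$,
$$v_p(x_i-z_{q_i})\ge N,\qquad v_p(y_i)=v_p(z_{q_i})-v_p(a_i),\qquad v_p(\omega_i-q'_i)\ge N.\tag{12}$$
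The third assertion holds for $i=0$. Assume it holds for $i-1$.

- Since $q_i\ne q'_{i-1}$, we have $v_p(\omega_{i-1}-q_i)<N$. The contrapositive of (11) gives the first assertion.
- It follows that $v_p(x_i)=v_p(z_{q_i})<0$. Since $b_i$ is an integer, the second assertion follows.
- Since $R\mid a_i$, we get $v_p(y_i)<-v_p(R)\le v_p(z_{q'_i})$. So $v_p(y_i-z_{q'_i})<0$, and (11) gives the third assertion.

This proves (12) by induction.

**Decoding.** We now recover the last run from $\omega_s$.

By (12), $q'_s$ is the unique $q\in\{0,\dots,K\}$ with $v_2(\omega_s-q)\ge N$. It equals $0$ exactly when the word is empty. Otherwise it determines $y_s=c_{q'_s}^{-1}(\omega_s)$.

We have $-v_2(y_s)=q_s+v_2(a_s)$, where $K\mid v_2(a_s)$ and $1\le q_s\le K$. This determines $q_s$. Then (12) determines $v_p(a_s)$ for every prime $p\mid R$, and by (6) these valuations determine $a_s$.

It remains to find the integer $b_s=x_s-a_sy_s$. The condition $v_2(x_s-z_{q_s})\ge N$ determines it modulo $2^N$. The condition $|x_s|\le M+1$ confines it to an interval of length $2M+2<2^N$. So $b_s$ is determined.

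We now know the endpoints and label of the last run, and therefore also $\omega_{s-1}$. Repeating the argument proves property 3. ∎

## 5. Proof of Theorem 1

The matrices will be indexed by the edges of the automaton, partitioned by track. The number of edges does not depend on $t$.

The matrix $\Phi=\begin{pmatrix}M&-M\\1&1\end{pmatrix}$ maps $[0,\infty]$ onto $[-M,M]$, and it maps $1$ to $0$. By property 2 of Lemma 6, $\Phi^{-1}G_e\Phi$ maps $[0,\infty]$ into $(0,\infty)$.

The images of $0$ and $\infty$ show that each column of this matrix has two nonzero entries of equal sign. The absence of a pole on $[0,\infty]$ shows that the two bottom entries have equal sign. So all four entries have the same sign.

Let $D>0$ be a common denominator of all these matrices. Put
$$A_e=\pm D\,\Phi^{-1}G_e\Phi,$$
with the sign chosen to make the entries positive. These are nonsingular integer matrices, computable from $t$.

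The direction of the vector $A_{e_r}\cdots A_{e_1}\binom11$ determines $G_{\mathbf e}(0)$. By property 3, it therefore determines the endpoints and label of every run of $\mathbf e$. Distinct edges differ in their endpoints or their label, so the $A_e$ are distinct.

**Suppose $t\notin W$.** By Lemmas 3 and 5 there is no collision. So each run is determined by its endpoints and label. The direction of the vector therefore determines the whole word. This proves (b).

**Suppose $t\in W$.** By Lemmas 3 and 5, some $\mathcal X$-path collides with some $\mathcal Y$-path. They have equally many edges, and by property 1 they give the same matrix $G_{\mathbf e}$. The corresponding products of the $A_e$ therefore agree up to sign. Both have positive entries, so they are equal. This proves (a). ∎

### Remarks

1. By property 3 and (6), equal products always come from words of equal length. So no $A_e$ is a product of two or more generators. In case (a), the semigroup is therefore not free on any generating set, and abstract freeness is undecidable as well.
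2. The constant $g$ is very large, and our matrices are not triangular. The theorem does not settle the restricted cases of two generators or of triangular $2\times2$ matrices.

## References

1. E. Allender, F. Wang. On the power of algebraic branching programs of width two. *Comput. Complexity* 25 (2016).
2. P. Bell, V. Halava, T. Harju, J. Karhumäki, I. Potapov. Matrix equations and Hilbert's tenth problem. *Internat. J. Algebra Comput.* 18 (2008).
3. P. Bell, M. Hirvensalo, I. Potapov. The identity problem for matrix semigroups in $\mathrm{SL}_2(\mathbb Z)$ is NP-complete. *SODA* 2017.
4. P. Bell, I. Potapov. On the undecidability of the identity correspondence problem and its applications for word and matrix semigroups. *Internat. J. Found. Comput. Sci.* 21 (2010).
5. V. Blondel, J. Cassaigne, J. Karhumäki. Freeness of multiplicative matrix semigroups. In *Unsolved Problems in Mathematical Systems and Control Theory*, Princeton University Press, 2004.
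6. K. Bringmann, C. Ikenmeyer, J. Zuiddam. On algebraic branching programs of small width. arXiv, February 2017; *J. ACM* 65 (2018).
7. J. Cassaigne, T. Harju, J. Karhumäki. On the undecidability of freeness of matrix semigroups. *Internat. J. Algebra Comput.* 9 (1999).
8. J. Cassaigne, F. Nicolas. On the decidability of semigroup freeness. *RAIRO Theor. Inform. Appl.* 46 (2012).
9. É. Charlier, J. Honkala. The freeness problem over matrix semigroups and bounded languages. *Inform. and Comput.* 237 (2014).
10. R. Dong. Recent advances in algorithmic problems for semigroups. arXiv:2309.10943.
11. V. Halava, T. Harju. On Markov's undecidability theorem for integer matrices. *Semigroup Forum* 75 (2007).
12. M. Kumar. On the power of border of depth-3 arithmetic circuits. *ACM Trans. Comput. Theory* 12 (2020).
13. D. Klarner, J.-C. Birget, W. Satterfield. On the undecidability of the freeness of integer matrix semigroups. *Internat. J. Algebra Comput.* 1 (1991).
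14. S.-K. Ko, I. Potapov. Matrix semigroup freeness problems in $\mathrm{SL}(2,\mathbb Z)$. *SOFSEM* 2017.
15. Yu. Matiyasevich. *Hilbert's Tenth Problem*. MIT Press, 1993.
16. *Mortality Is Undecidable for $2\times2$ Integer Matrices*. arXiv:2611.06562, November 2026.
17. I. Potapov, P. Semukhin. Decidability of the membership problem for $2\times2$ integer matrices. *SODA* 2017.
18. J. Tits. Free subgroups in linear groups. *J. Algebra* 20 (1972).
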